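\documentclass[11pt]{amsproc}

\usepackage{amsmath,amsthm,amssymb,mathtools,bm}
\allowdisplaybreaks
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\bg}{\bm{\gamma}}
\newcommand{\bv}{\bm{v}}
\newcommand{\by}{\bm{y}}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Non-zero finite zeta values at most primes]{Many of the numbers $B_{p-3},B_{p-5},\ldots,B_{p-s}$ are non-zero modulo most primes $p$}
\author{Claude}
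\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for most primes $p$ at least $s^{2/3-\varepsilon}$ of the Bernoulli numbers $B_{p-k}$ with $3\le k\le s$ are non-zero modulo $p$. The proportion of exceptional primes up to $x$ decays like a power of $s$, uniformly for $s\le x^{2/3}$. It follows that at least a constant times $(s^2/\log s)^{1/3}$ of the finite zeta values $Z_\calA(k)$ with $k\le s$ are irrational.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

Write $B_n$ for the Bernoulli numbers. For a prime $p$ and $2\le k\le p-3$, put
\[
 Z_p(k)\coloneqq\frac{B_{p-k}}{k}\bmod p\ \in\F_p.
\]
Kaneko and Zagier~\cite{KZ} regard the element $Z_\calA(k)\coloneqq(Z_p(k))_p$ of the $\Q$-algebra $\calA\coloneqq\prod_p\F_p\big/\bigoplus_p\F_p$ as the finite counterpart of $\zeta(k)$. It vanishes for even $k$. For each odd $k\ge3$, one expects $Z_p(k)\ne0$ for a set of primes of density one.

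Matsusaka~\cite{Matsusaka} proved by a determinant method that $Z_\calA(3)$ and $Z_\calA(5)$ are not both zero, and so obtained the first non-zero finite multiple zeta value of positive weight. Bachmann~\cite{Bachmann} then proved $Z_\calA(3)\ne0$, and the preprint~\cite{Quarter} gives $Z_p(3)\ne0$ for more than a quarter of the primes. These results concern the weights $3$ and $5$. We let the weight grow, and we count the non-zero values \emph{at each prime separately}.

Let $s\ge3$ be an integer, and let $\bg=(\gamma_k)$ be a family of rational numbers indexed by the odd integers $3\le k\le s$. Let $d$ be their least common denominator, and put $H\coloneqq\max(d,\max_k|\gamma_k|)$. For a prime $p>s+2$ with $p\nmid d$, define
\[
 R_p(s;\bg)\coloneqq\#\{3\le k\le s:\ k\text{ odd},\ Z_p(k)\ne\gamma_k\text{ in }\F_p\}.
\]
The main case is $\bg=\bm0$, where $d=H=1$. Then $R_p(s)\coloneqq R_p(s;\bm0)$ counts the $B_{p-k}$ with $3\le k\le s$ that are non-zero modulo $p$.

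\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for all $s$ and $\bg$ as above and all real numbers $r\ge\sqrt s$ and $x\ge\max(s,\log H)^{3/2}$,
\[
 \#\{s+2<p\le x:\ p\nmid d,\ R_p(s;\bg)\le r\}
 \le C\,\frac{r^3\log s}{s^2}\cdot\frac{x}{\log x}.
\]
\end{theorem}

The $r$ indices at which $Z_p(k)\ne\gamma_k$ may vary arbitrarily with $p$, and $s$ may be a power of $x$. This uniformity gives a statement for all $s$ at once.

\begin{corollary}\label{cor:most-primes}
Let $0<\varepsilon\le1/6$, $s_0\ge4$ and $x\ge2$. With at most $O_\varepsilon\bigl(s_0^{-3\varepsilon}\log s_0\cdot x/\log x\bigr)$ exceptions, every prime $p\le x$ satisfies
\[
 R_p(s)\ge s^{2/3-\varepsilon}\qquad\text{for all integers }s\text{ with }s_0\le s\le p^{2/3}.
\]
\end{corollary}

Thus the conclusion holds for almost all primes if $s_0$ tends to infinity with $x$, however slowly. For $s_0=x^\theta$ with fixed $\theta>0$, there are only $O(x^{1-3\varepsilon\theta})$ exceptions. By Herbrand's theorem~\cite[Theorem~6.17]{Washington}, each index $k$ counted by $R_p(s)$ gives a trivial $\omega^k$-eigenspace in the $p$-part of the class group of $\Q(\mu_p)$, where $\omega$ is the Teichm\"uller character.

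In $\calA$ we obtain the following.

\begin{corollary}\label{cor:irrational}
There is an absolute constant $C'>0$ such that, for all large $s$, at least $C'(s^2/\log s)^{1/3}$ of the elements $Z_\calA(k)$ with $3\le k\le s$ lie outside $\Q$. In particular, $Z_\calA(k)\ne0$ for infinitely many $k$.
\end{corollary}

For comparison, Fischler, Lai, Sprang and Zudilin~\cite{FLSZ} recently found $2.78\sqrt{s\log\log s/\log s}$ irrational numbers among the real odd zeta values up to $\zeta(s)$. Our results fall short of the expected truth: the exponent should be $1$, and we do not decide whether $Z_\calA(k)\ne0$ for any particular $k\ge5$.

The outline of the proof is Matsusaka's: a rational matrix that loses rank modulo many primes has minors that are too divisible for their size. As in~\cite{Bachmann}, the loss of rank comes from sums of rational functions over intervals of $\F_p$. The idea that dilation by $\lambda$ multiplies the value of weight $k$ by $\lambda^k$ comes from the elimination technique of Zudilin~\cite{Zudilin}, Sprang~\cite{Sprang}, Fischler--Sprang--Zudilin~\cite{FSZ} and Lai--Yu~\cite{LY}. So does the use of zeros at rational points to control denominators. Denominators that grow only logarithmically with the weight also play a role in Fischler's work~\cite{Fischler}.

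We depart from the elimination technique in two ways. First, each of the roughly $n$ dilations has its own polynomial factor, of degree about $nm$, where $m$ is a large parameter. A common factor would need degree about $n^2m$. Second, we do not eliminate the unknown values. We repeat the construction along every arithmetic progression of small modulus. This adds many rows, while each unknown value still contributes only $O(nm)$ to the rank. One matrix therefore serves all possible sets of $r$ indices.

Section~\ref{sec:matrix} constructs this matrix $K$ and bounds its rank modulo $p$. Section~\ref{sec:upper} shows that $K$ has a non-zero maximal minor $D$ and bounds $|D|$ from above. Section~\ref{sec:lower} bounds $|D|$ from below, and Section~\ref{sec:proofs} compares the two bounds. Implied constants are absolute unless indicated.

\section{The matrix \texorpdfstring{$K$}{K}}\label{sec:matrix}

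The letters $p$ and $\ell$ denote primes, $\varphi$ is Euler's function, and $[T^k]F$ is the coefficient of $T^k$ in $F$. We set $\gamma_k\coloneqq0$ if $k=1$ or $k$ is even. Until the end of Section~\ref{sec:lower}, we fix positive integers $n$, $m$ and $Q$ with
\begin{equation}\label{eq:parameters}
 n\ge40,\qquad n^2\ge s,\qquad Q=\lceil400n^2/s\rceil,\qquad Q^2\le n,\qquad m\ge4n,
\end{equation}
and we put $M\coloneqq2nm$. These conditions imply $Q\le n\le s$ and $M\ge8s$. The dilations will be taken from
\[
 \Lambda\coloneqq\Bigl\{\lambda\in\Z:\ 2\le\lambda\le n,\ \sum_{\ell\mid\lambda}\frac1\ell\le\frac12\Bigr\}.
\]

\begin{lemma}\label{lem:sieve}
We have $|\Lambda|\ge n/20$. For every $\lambda\in\Lambda$,
\[
 \sum_{\substack{1\le q\le Q\\ \gcd(q,\lambda)=1}}\frac{\varphi(q)}q\ge\frac Q{25}.
\]
\end{lemma}

\begin{proof}
We use $\sum_\ell\ell^{-2}=0.452\ldots<0.46$. Since $\sum_{\lambda\le n}\sum_{\ell\mid\lambda}1/\ell<0.46n$, the inner sum exceeds $1/2$ for fewer than $0.92n$ values of $\lambda$. Hence $|\Lambda|\ge0.08n-1\ge n/20$. Since $\varphi(q)/q\ge1-\sum_{\ell\mid q}1/\ell$, the sum in the lemma is at least
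\[
 \sum_{q=1}^Q\Bigl(1-\sum_{\ell\mid q}\frac1\ell-\sum_{\ell\mid\gcd(q,\lambda)}1\Bigr)
 \ge Q\Bigl(1-\sum_\ell\frac1{\ell^2}-\sum_{\ell\mid\lambda}\frac1\ell\Bigr)\ge\frac Q{25}.\qedhere
\]
\end{proof}

For $\lambda\in\Lambda$, $1\le q\le Q$ and an integer $j\ge0$, define
\begin{equation}\label{eq:g}
 g_{\lambda,q,j}(X)\coloneqq
 \sum_{u=1}^{\lambda\lfloor j/q\rfloor}\frac1{X-j+qu/\lambda}
 -\sum_{u=1}^{\lfloor j/q\rfloor}\frac\lambda{X-j+qu}\ \in\Q(X).
\end{equation}
The poles of this function are simple and lie in $\lambda^{-1}\Z\cap[0,j)$. Modulo $p$, its expansion at $j$ is governed by the values $Z_p(k)$.

\begin{lemma}\label{lem:congruence}
Let $p>M$ and $\lambda\in\Lambda$. Put $w_\lambda(t)\coloneqq\lfloor\lambda t/p\rfloor$ and $V_k(\lambda)\coloneqq\sum_{t=1}^{p-1}w_\lambda(t)t^{-k}\in\F_p$. Let $1\le q\le Q$ and $0\le j<m$, and let $c$ be the least non-negative residue of $j$ modulo $q$. Then
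\begin{equation}\label{eq:congruence}
 g_{\lambda,q,j}(j+T)=\sum_{t=m}^{p-1}\frac{w_\lambda(t)}{j+T-c-qt}
 +\sum_{k\ge1}V_k(\lambda)q^{-k}T^{k-1}\qquad\text{in }\F_p[[T]].
\end{equation}
Moreover, $V_k(\lambda)=(\lambda^k-\lambda)Z_p(k)$ for $2\le k\le s$.
\end{lemma}

\begin{proof}
Write $j=c+qU$, so that $0\le U<m$ and $\lambda U<p$. Let $\langle a\rangle$ be the least non-negative residue of $a$ modulo $p$, and let $\mathbf1$ denote the indicator of a condition. For $0\le t<p$, we have $pw_\lambda(t)=\lambda t-\langle\lambda t\rangle$ and
\[
 \langle t-U\rangle=t-U+p\,\mathbf1_{t<U},\qquad
 \langle\lambda t-\lambda U\rangle=\langle\lambda t\rangle-\lambda U+p\,\mathbf1_{\langle\lambda t\rangle<\lambda U}.
\]
It follows that
\[
 \mathbf1_{\langle\lambda t\rangle<\lambda U}-\lambda\,\mathbf1_{t<U}
 =w_\lambda(t)-w_\lambda(\langle t-U\rangle).
\]
Divide by $T+q(U-t)$ in $\F_p[[T]]$ and sum over $t\ne U$. The first indicator selects $t\equiv U-u/\lambda$ with $1\le u\le\lambda U$, and the second selects $t=U-u$ with $1\le u\le U$. So the left-hand side becomes $g_{\lambda,q,j}(j+T)$. On the right, $w_\lambda(t)$ gives the first sum in~\eqref{eq:congruence}, because $w_\lambda(t)=0$ for $t<m$. The last term gives $\sum_{v=1}^{p-1}w_\lambda(v)/(qv-T)$, which is the second sum.

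Now let $2\le k\le s$, so that $k\le p-3$. If $k$ is even, the relation $w_\lambda(t)+w_\lambda(p-t)=\lambda-1$ gives $2V_k(\lambda)=(\lambda-1)\sum_tt^{-k}=0$, and $Z_p(k)=0$ as well. For odd $k$ we use Voronoi's congruence~\cite[Proposition~15.2.3]{IR}. It states that, for even $2\le h\le p-3$ and $p\nmid\lambda$,
\[
 (\lambda^h-1)B_h\equiv h\lambda^{h-1}\sum_{t=1}^{p-1}t^{h-1}\Bigl\lfloor\frac{\lambda t}p\Bigr\rfloor\pmod p.
\]
The choice $h=p-k$ yields $V_k(\lambda)=(\lambda^k-\lambda)B_{p-k}/k$.
\end{proof}

We subtract from $g_{\lambda,q,j}$ the part of the second sum that $\bg$ predicts, namely
\[
 e_{\lambda,q}(T)\coloneqq\sum_{k=1}^s(\lambda^k-\lambda)\gamma_kq^{-k}T^{k-1}.
\]
This is zero in the main case $\bg=\bm0$.

\begin{definition}\label{def:K}
The rational matrix $K$ has rows $(q,j,k)$ with $1\le q\le Q$, $0\le j<m$, $0\le k<s$, and columns $(\lambda,i)$ with $\lambda\in\Lambda$, $nm\le i<2nm$. Its entries are
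\[
 K_{(q,j,k),(\lambda,i)}\coloneqq
 [T^k]\binom{\lambda(j+T)}i\bigl(g_{\lambda,q,j}(j+T)-e_{\lambda,q}(T)\bigr).
\]
We write $N\coloneqq|\Lambda|\,nm$ for the number of columns.
\end{definition}

Lemma~\ref{lem:sieve} gives $N\ge n^2m/20$. To a vector $\by=(y_{\lambda,i})$ we attach the polynomials
\begin{equation}\label{eq:P}
 P_\lambda(X)\coloneqq\sum_{i=nm}^{2nm-1}y_{\lambda,i}\binom{\lambda X}i\qquad(\lambda\in\Lambda),
\end{equation}
which have degree less than $M$. The coordinate $(q,j,k)$ of $K\by$ is then the coefficient of $(X-j)^k$ in the expansion at $X=j$ of
\begin{equation}\label{eq:Ky}
 \sum_{\lambda\in\Lambda}P_\lambda(X)\bigl(g_{\lambda,q,j}(X)-e_{\lambda,q}(X-j)\bigr).
\end{equation}

\begin{proposition}\label{prop:reduction}
Let $p>M$ and $p\nmid d$. Then the entries of $K$ are $p$-integral, and
\[
 \rank_{\F_p}K\le2Q^2p+\bigl(R_p(s;\bg)+1\bigr)M.
\]
\end{proposition}

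\begin{proof}
The denominators in Definition~\ref{def:K} involve only $d$ and positive integers less than $M$, so the entries are $p$-integral. Let $\by\in\F_p^N$. By Lemma~\ref{lem:congruence}, the function~\eqref{eq:Ky} is congruent modulo $(X-j)^s$ to
\[
 F_{q,c}(X)+\sum_{k=1}^sq^{-k}(X-j)^{k-1}C_k(X),
\]
where $c$ is the residue of $j$ modulo $q$ and
\[
 F_{q,c}(X)\coloneqq\sum_{t=m}^{p-1}\frac{\sum_\lambda w_\lambda(t)P_\lambda(X)}{X-c-qt},\qquad
 C_k(X)\coloneqq\sum_\lambda\bigl(V_k(\lambda)-(\lambda^k-\lambda)\gamma_k\bigr)P_\lambda(X).
\]
Hence $\by\mapsto K\by$ factors through the linear map $\by\mapsto((F_{q,c})_{q,c},(C_k)_k)$.

There are at most $Q^2$ pairs $(q,c)$. Each $F_{q,c}$ lies in the span of the functions $1/(X-c-qt)$ and the polynomials of degree less than $M$. This span has dimension at most $p+M\le2p$. The polynomials $C_k$ have degree less than $M$ and do not depend on $q$ or $j$. By the last assertion of Lemma~\ref{lem:congruence}, $C_k=0$ unless $k=1$ or $k$ is counted by $R_p(s;\bg)$. Adding these dimensions proves the bound.
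\end{proof}

We record two formulas for estimating the entries. Fix a row $(q,j,k)$ and a column $(\lambda,i)$, and put $z\coloneqq\lambda j$ and $Y\coloneqq\lambda T$. Since $0\le z<nm\le i$, we have
\begin{subequations}
\begin{gather}
 \binom{\lambda(j+T)}i=\frac{(-1)^{i-1-z}}{i\binom{i-1}z}\,Y
 \prod_{u=1}^z\Bigl(1+\frac Yu\Bigr)\prod_{u=1}^{i-1-z}\Bigl(1-\frac Yu\Bigr),\label{eq:binomial}\\
 g_{\lambda,q,j}(j+T)=\sum_{u=1}^{\lambda\lfloor j/q\rfloor}\frac\lambda{Y+qu}
 -\sum_{u=1}^{\lfloor j/q\rfloor}\frac{\lambda^2}{Y+\lambda qu}.\label{eq:g-Y}
\end{gather}
\end{subequations}
Every denominator in~\eqref{eq:g-Y} has the form $Y+v$ with $1\le v\le z$, and therefore cancels against a factor of~\eqref{eq:binomial}.

\section{An upper bound for \texorpdfstring{$|D|$}{|D|}}\label{sec:upper}

We first show that a non-zero minor of size $N$ exists. The argument is modelled on Shidlovskii's lemma~\cite{Shidlovskii}, with translation in place of differentiation.

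\begin{lemma}\label{lem:rank}
We have $\rank_\Q K=N$.
\end{lemma}

\begin{proof}
Suppose that $K\by=0$ for some non-zero $\by\in\Q^N$. The polynomials~\eqref{eq:P} are not all zero. Let $\mu$ be the largest $\lambda\in\Lambda$ with $P_\lambda\ne0$. For every integer $j\ge0$, put
\[
 S_{q,j}(X)\coloneqq\sum_{\lambda\in\Lambda}P_\lambda(X)g_{\lambda,q,j}(X).
\]
Since $P_\lambda$ vanishes on $\lambda^{-1}\Z\cap[0,m)$, the function $S_{q,j}$ is a polynomial of degree less than $M$ whenever $j\le m$.

Let $j,h\ge0$, and let $0\le c<q$ satisfy $j\equiv c\pmod q$. Then $\lfloor(j+h)/q\rfloor=\lfloor j/q\rfloor+\lfloor(c+h)/q\rfloor$. Splitting the sums in~\eqref{eq:g} accordingly gives $g_{\lambda,q,j+h}(X+h)=g_{\lambda,q,j}(X)+g_{\lambda,q,c+h}(X+h)$, and hence
\begin{equation}\label{eq:shift}
 S_{q,j+h}(X+h)=S_{q,c+h}(X+h)+\sum_\lambda P_\lambda(X+h)g_{\lambda,q,j}(X).
\end{equation}

\emph{Step 1: a matrix of translates.} Consider the infinite matrix over $\Q(X)$ with rows
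\[
 \bv_h(X)\coloneqq\Bigl(\bigl(P_\lambda(X+h)\bigr)_{\lambda\in\Lambda},\
 \bigl(S_{q,c+h}(X+h)\bigr)_{0\le c<q\le Q}\Bigr)\qquad(h=0,1,2,\ldots).
\]
We label its columns by $\lambda$ and by $(q,c)$. Its rank $\rho$ satisfies $1\le\rho\le n+Q^2\le2n$.

There is a square matrix $\Gamma(X)$ over $\Q(X)$, independent of $h$, such that $\bv_{h+1}(X)=\bv_h(X+1)\Gamma(X)$. Indeed, the entries of $\bv_{h+1}(X)$ in the columns $\lambda$, and in the columns $(q,c)$ with $c<q-1$, are entries of $\bv_h(X+1)$. For the column $(q,q-1)$, apply~\eqref{eq:shift} with $j=q$ and with $X+1$ in place of $X$. So if one row lies in the span of the preceding rows, all later rows lie in that span. Thus $\bv_0,\ldots,\bv_{\rho-1}$ form a basis of the row space.

\emph{Step 2: independent columns.} Choose $\Lambda_0\subset\Lambda$ such that $(P_\lambda)_{\lambda\in\Lambda_0}$ is a basis of the $\Q$-span of all the $P_\lambda$, and put
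\[
 \calJ\coloneqq\{(q,c):\ 1\le q\le Q,\ \gcd(q,\mu)=1,\ 0\le c<\varphi(q)\}.
\]
We claim that the columns labelled by $\Lambda_0$ and $\calJ$ are linearly independent over $\Q(X)$. After clearing denominators, a relation among them reads
\begin{equation}\label{eq:relation}
 \sum_{(q,c)\in\calJ}A_{q,c}(X)S_{q,c+h}(X+h)=\sum_{\lambda\in\Lambda_0}A_\lambda(X)P_\lambda(X+h)
 \qquad(h\ge0),
\end{equation}
with $A_{q,c},A_\lambda\in\Q[X]$.

Let $v$ be a negative integer prime to $\mu$, and put $\xi\coloneqq v/\mu$. Then $\xi\notin\lambda^{-1}\Z$ for $1\le\lambda<\mu$, so $g_{\lambda,q,c+h}(X+h)$ is regular at $\xi$ for $\lambda<\mu$. For large $h$, the function $g_{\mu,q,c+h}(X+h)$ has a simple pole at $\xi$ with residue $1$ if $v\equiv\mu c\pmod q$, and is regular there otherwise. We also have $P_\mu(\xi+h)\ne0$ for large $h$. Taking residues at $\xi$ in~\eqref{eq:relation} therefore gives
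\[
 \sum_{\substack{(q,c)\in\calJ\\ v\equiv\mu c\ (\mathrm{mod}\ q)}}A_{q,c}(v/\mu)=0.
\]
Fix $a\in\Z$. By the Chinese remainder theorem, infinitely many negative $v$ prime to $\mu$ satisfy $v\equiv\mu a\pmod q$ for all $q\le Q$ prime to $\mu$. We obtain the polynomial identity
\begin{equation}\label{eq:periodic}
 \sum_{(q,c)\in\calJ}\mathbf1_{a\equiv c\ (\mathrm{mod}\ q)}\,A_{q,c}(X)=0\qquad(a\in\Z).
\end{equation}
Suppose that some $A_{q,c}$ is non-zero, and let $q_0$ be the largest such $q$. Multiply~\eqref{eq:periodic} by $\zeta^a$, where $\zeta$ is a primitive $q_0$-th root of unity, and sum over $a$ modulo $Q!$. The terms with $q<q_0$ contribute zero because $\zeta^q\ne1$. We are left with $\sum_{c<\varphi(q_0)}\zeta^cA_{q_0,c}(X)=0$, which is impossible since $\zeta$ has degree $\varphi(q_0)$ over $\Q$.

Thus all $A_{q,c}$ vanish. Now~\eqref{eq:relation} holds for infinitely many $h$, so $\sum_{\lambda\in\Lambda_0}A_\lambda(X)P_\lambda(X')=0$ in $\Q[X,X']$. By the choice of $\Lambda_0$, all $A_\lambda$ vanish too. This proves the claim.

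\emph{Step 3: counting zeros.} Extend the columns labelled by $\Lambda_0$ and $\calJ$ to a set of $\rho$ independent columns. Together with the rows $0\le h<\rho$, they define a non-zero minor $W(X)$. Since $c+h<Q+2n\le m$, all its entries are polynomials of degree less than $M$. Hence
\[
 W\in\Q[X],\qquad\deg W<2nM=4n^2m.
\]

Let $0\le j\le m/2$, and let $(q,c)\in\calJ$ satisfy $j\equiv c\pmod q$. For $h<\rho$ we have $j+h<m$. Since $K\by=0$, the function~\eqref{eq:Ky} with $j+h$ in place of $j$ vanishes to order at least $s$ at $j+h$. By~\eqref{eq:shift}, this means that
\[
 S_{q,c+h}(X+h)\equiv\sum_{\lambda\in\Lambda}P_\lambda(X+h)\bigl(e_{\lambda,q}(X-j)-g_{\lambda,q,j}(X)\bigr)
 \pmod{(X-j)^s}.
\]
The factors in parentheses are regular at $j$ and independent of $h$. Each $P_\lambda$ is a $\Q$-linear combination of those indexed by $\Lambda_0$. So, in the local ring at $j$, we can subtract a combination of the columns in $\Lambda_0$ to make the column $(q,c)$ divisible by $(X-j)^s$. It follows that $W$ vanishes at $j$ to order at least
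\[
 s\cdot\#\{(q,c)\in\calJ:\ j\equiv c\ (\mathrm{mod}\ q)\}.
\]
Each residue class modulo $q$ contains at least $\lfloor m/(2q)\rfloor\ge m/(4q)$ integers in $[0,m/2]$. Summing over $j$, and using Lemma~\ref{lem:sieve} and~\eqref{eq:parameters}, we reach the contradiction
\[
 \deg W\ge\frac{sm}4\sum_{\substack{1\le q\le Q\\ \gcd(q,\mu)=1}}\frac{\varphi(q)}q
 \ge\frac{smQ}{100}\ge4n^2m.\qedhere
\]
\end{proof}

We fix $N$ linearly independent rows of $K$, and let $D\in\Q^\times$ be the determinant of the resulting square matrix.

\begin{proposition}\label{prop:upper}
We have $\log|D|\le O\bigl(N(M\log s+\log H)\bigr)$.
\end{proposition}

\begin{proof}
Consider an entry of $K$, and let $|Y|=1/2$, that is, $|T|=1/(2\lambda)$. Since $\prod_{u=1}^a(1+1/u)=a+1$, the right-hand side of~\eqref{eq:binomial} has absolute value at most $M^2$. By~\eqref{eq:g-Y} and the definition of $e_{\lambda,q}$,
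\[
 |g_{\lambda,q,j}(j+T)|\le4\lambda^2m\le M^2,\qquad
 |e_{\lambda,q}(T)|\le H\sum_{k\ge1}\lambda^k(2\lambda)^{1-k}\le M^2H.
\]
Cauchy's inequality bounds the entry by $2M^4H(2n)^s$. Expanding the determinant gives $|D|\le\bigl(2NM^4H(2n)^s\bigr)^N$. The proposition follows because $N\le M^2$ and $n\le s\le M$.
\end{proof}

\section{A lower bound for \texorpdfstring{$|D|$}{|D|}}\label{sec:lower}

For $y>0$, let $L(y)$ be the least common multiple of the positive integers not exceeding $y$, with $L(y)=1$ if there are none. Put
\[
 \Delta\coloneqq\prod_{h=1}^sL(M/h).
\]
Chebyshev's estimate $\log L(y)=O(y)$ gives
\begin{equation}\label{eq:Delta}
 \log\Delta=O(M\log s).
\end{equation}

\begin{lemma}\label{lem:denominator}
Every entry in the row $(q,j,k)$ of $K$ becomes an integer after multiplication by $dq^s\Delta^3$.
\end{lemma}

\begin{proof}
A product of at most $s$ distinct integers in $[1,M]$ divides $\Delta$. Indeed, a prime power $\ell^a$ divides at most $\min(s,\lfloor M/\ell^a\rfloor)$ of these integers. This is also the number of $h\le s$ with $\ell^a\mid L(M/h)$, and it remains to sum over $a\ge1$.

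Expanding the integrand in
\[
 \frac1{i\binom{i-1}z}=\int_0^1y^z(1-y)^{i-1-z}\,\mathrm dy
\]
shows that $i\binom{i-1}z$ divides $L(i)$, and hence $\Delta$. In each of the two products in~\eqref{eq:binomial}, the coefficients of $1,Y,\ldots,Y^{s-1}$ are sums of reciprocals of products of at most $s$ distinct integers in $[1,M]$, up to sign. So they lie in $\Delta^{-1}\Z$. The same is true for
\[
 \frac1{Y+v}\prod_{u=1}^z\Bigl(1+\frac Yu\Bigr)=\frac1v\prod_{\substack{1\le u\le z\\ u\ne v}}\Bigl(1+\frac Yu\Bigr)
 \qquad(1\le v\le z).
\]
By~\eqref{eq:binomial} and~\eqref{eq:g-Y}, the coefficients of $1,T,\ldots,T^{s-1}$ in both $\binom{\lambda(j+T)}i$ and $\binom{\lambda(j+T)}ig_{\lambda,q,j}(j+T)$ therefore lie in $\Delta^{-3}\Z$. Finally, $dq^se_{\lambda,q}(T)\in\Z[T]$.
\end{proof}

\begin{proposition}\label{prop:lower}
Let $\calE$ be a finite set of primes $p>M$ with $p\nmid d$ and $\rank_{\F_p}K\le N/2$. Then
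\[
 \log|D|\ge\frac N2\sum_{p\in\calE}\log p-O\bigl(N(M\log s+\log H)\bigr).
\]
\end{proposition}

\begin{proof}
Multiply each of the $N$ chosen rows by the factor in Lemma~\ref{lem:denominator}. We obtain an integer matrix whose determinant $D'$ satisfies
\[
 0<|D'|\le(dQ^s\Delta^3)^N|D|.
\]
For $p\in\calE$, this matrix has rank at most $N/2$ modulo $p$. So at least $N/2$ of the diagonal entries of its Smith normal form are multiples of $p$, and $\log|D'|\ge(N/2)\sum_{p\in\calE}\log p$. By~\eqref{eq:Delta} and $Q\le s\le M$, we have $\log(dQ^s\Delta^3)=O(M\log s+\log H)$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
There are $O(x/\log x)$ primes up to $x$, and $\log s>1$. After enlarging $C$, we may therefore assume that $401^2\cdot321^3\,r^3\le s^2$. Put
\[
 n\coloneqq\lceil320r\rceil,\qquad Q\coloneqq\lceil400n^2/s\rceil,\qquad m\coloneqq\lceil160Q^2x/n^2\rceil.
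\]
We have $40\le n\le321r$ and $n^2\ge s$. Hence $Q\le401n^2/s$, and our assumption gives $Q^2\le n$. Since $nx\ge\sqrt s\cdot s^{3/2}=s^2$, we also have $m\ge4n^2x/s^2\ge4n$. Thus~\eqref{eq:parameters} holds. Moreover,
\begin{equation}\label{eq:M}
 M=O\Bigl(\frac{r^3x}{s^2}\Bigr),\qquad
 M\ge\frac{n^3x}{s^2}\ge\frac x{\sqrt s}\ge x^{2/3}\ge\log H.
\end{equation}

Let $\calE$ be the set of primes $p$ with $M<p\le x$, $p\nmid d$ and $R_p(s;\bg)\le r$. For $p\in\calE$, Proposition~\ref{prop:reduction} gives
\[
 \rank_{\F_p}K\le2Q^2x+4rnm\le\frac{n^2m}{80}+\frac{n^2m}{80}\le\frac N2.
\]
Comparing Propositions~\ref{prop:upper} and~\ref{prop:lower}, and dividing by $N$, we obtain
\[
 \sum_{p\in\calE}\log p=O(M\log s).
\]
Each $p\in\calE$ satisfies $\log p\ge\log M\ge\frac23\log x$, so $|\calE|=O(M\log s/\log x)$. There are also at most $O(M/\log M)=O(M/\log x)$ primes $p\le M$. The first estimate in~\eqref{eq:M} completes the proof.
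\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:most-primes}]
Suppose that $p\le x$ and $R_p(s)<s^{2/3-\varepsilon}$ for some $s$ with $s_0\le s\le p^{2/3}$. Note that $p\ge s^{3/2}>s+2$. Let $\sigma$ be the power of $2$ with $\sigma\le s<2\sigma$. Then
\[
 \sigma\ge4,\qquad s_0/2<\sigma\le x^{2/3},\qquad R_p(\sigma)\le R_p(s)\le2\sigma^{2/3-\varepsilon}.
\]
Apply Theorem~\ref{thm:main} with $\sigma$ in place of $s$, with $\bg=\bm0$, and with $r=2\sigma^{2/3-\varepsilon}\ge\sqrt\sigma$. A given $\sigma$ arises from at most $8C\sigma^{-3\varepsilon}\log\sigma\cdot x/\log x$ primes. The sum of $\sigma^{-3\varepsilon}\log\sigma$ over the powers of $2$ exceeding $s_0/2$ is $O_\varepsilon(s_0^{-3\varepsilon}\log s_0)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:irrational}]
Let $r_0$ be the number of odd $3\le k\le s$ with $Z_\calA(k)\notin\Q$. Put $\gamma_k\coloneqq Z_\calA(k)$ when this element is rational, and $\gamma_k\coloneqq0$ otherwise. Then $R_p(s;\bg)\le r_0$ for all but finitely many $p$. Apply Theorem~\ref{thm:main} with $r=\max(r_0,\sqrt s)$ and let $x\to\infty$. By the prime number theorem, $Cr^3\log s\ge s^2$. For large $s$ this rules out $r=\sqrt s$, and so $r_0\ge(s^2/(C\log s))^{1/3}$.
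\end{proof}

\end{document}
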